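\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bone}{\mathbf 1}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}

\title[Sampling spin systems on random bipartite graphs]{Efficient Sampling for Spin Systems on Random Regular Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

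\begin{abstract}
Consider a spin system with a nonnegative interaction matrix on a random biregular bipartite graph. We give a polynomial-time algorithm whose output converges to the Gibbs distribution in total variation whenever the maximizers of the first-moment exponent are nondegenerate. This condition holds for almost every interaction matrix, and it does not restrict the temperature, the degrees or the number of phases. In particular, we sample the ferromagnetic $q$-state Potts model on the random $\Delta$-regular graph for all $q,\Delta\ge3$ at every temperature. We also sample the hard-core model on the random $\Delta$-regular bipartite graph for all $\Delta\ge3$ at every noncritical fugacity. To our knowledge, earlier all-temperature samplers needed $q$ or $\Delta$ to be large. The algorithm draws a planted graph with its spins and turns it into the input graph by edge switchings, taken in random order. As in Li's sampler for $\mathbb Z_2$ synchronization, the steps have bounded total relative entropy, and an independence Metropolis chain removes the error.
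\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{s:intro}

Random regular bipartite graphs are a standard test for sampling algorithms. At low temperature their spin systems can split into several phases. This makes local Markov chains exponentially slow \cite{MWW09} and drives the hardness reductions of \cite{Sly10,GSV15}. Efficient samplers on the random graph itself have been found one model at a time, in restricted parameter ranges. For the closely related ferromagnetic Potts model on the random $\Delta$-regular graph, efficient sampling is conjectured to be possible for all $q,\Delta\ge3$ and all temperatures; see \cite{GGS24}. We treat these problems together.

Fix integers $\Delta_1\ge3$ and $\Delta_2\ge2$, finite spin sets $S_1,S_2$, and a matrix $B\in[0,\infty)^{S_1\times S_2}$. We always assume that the support of $B$, viewed as a bipartite graph on $S_1\sqcup S_2$, is connected. Let $m$ be a multiple of $\Delta_1$ and of $\Delta_2$. Take $m/\Delta_1$ left vertices and $m/\Delta_2$ right vertices, and give each vertex on side $s$ a set of $\Delta_s$ half-edges. A \emph{graph} is a bijection $G$ from the left half-edges to the right half-edges, and $\bbP_0$ is the uniform law on graphs. A configuration $\sigma$ gives each vertex on side $s$ a spin in $S_s$. The Gibbs distribution is
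\[
 \mu_G(\sigma)=\frac{\wt(G,\sigma)}{Z(G)},\qquad
 \wt(G,\sigma)=\prod_{uv\in G}B(\sigma_u,\sigma_v),\qquad Z(G)=\sum_\sigma\wt(G,\sigma).
\]
Zero entries are allowed, and external fields can be absorbed into $B$.

For a probability distribution $\rho$ on $\supp B$ with marginals $\rho_1,\rho_2$, the first-moment exponent is
\begin{equation}\label{eq:Psi}
 \Psi(\rho)=\sum_{x,y}\rho(x,y)\log B(x,y)+\mathsf H(\rho)-\gamma_1\mathsf H(\rho_1)-\gamma_2\mathsf H(\rho_2),
 \qquad \gamma_s=1-\frac1{\Delta_s},
\end{equation}
where $\mathsf H$ is entropy. Its maximizers are the \emph{dominant phases}. For a dominant phase $\pi$, let $\lambda(\pi)$ be the maximal correlation between the two coordinates under $\pi$, and put
\[
 b=\sqrt{(\Delta_1-1)(\Delta_2-1)}.
\]
Every dominant phase has $b\lambda(\pi)\le1$, with strict inequality exactly when the Hessian of $\Psi$ at $\pi$ is negative definite (Lemma~\ref{lem:phases}). We call $B$ \emph{nondegenerate} if the inequality is strict for every dominant phase. This is the Hessian dominance condition of \cite{GSV15}.

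\begin{thm}\label{thm:main}
Fix $\Delta_1,\Delta_2$ and a nondegenerate $B$. There is a randomized algorithm (Algorithm~\ref{alg:main}), with running time polynomial in $m$, that on input $G$ returns a configuration with law $\widehat\mu_G$ and a number $\widehat Z$ such that, for $G\sim\bbP_0$ and $m\to\infty$,
\[
 \bbE_0\|\widehat\mu_G-\mu_G\|_{\TV}\to0,\qquad \widehat Z/Z(G)\to1\quad\text{in probability}.
\]
The same holds for a uniformly random simple $(\Delta_1,\Delta_2)$-biregular bipartite graph.
\end{thm}

\begin{cor}\label{cor:examples}
Let $\Delta\ge3$. The conclusions of Theorem~\ref{thm:main} hold for:
\begin{enumerate}
\item the ferromagnetic $q$-state Potts model on the random $\Delta$-regular graph, for every $q\ge3$ and every inverse temperature $\beta>0$;
\item the hard-core model on the random $\Delta$-regular bipartite graph, at every fugacity other than $z_c=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$;
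\item proper $q$-colorings of the random $\Delta$-regular bipartite graph, for every even $q$ with $4\le q<\Delta$;
\item Lebesgue-almost every $B$ with a given connected support, for all $\Delta_1\ge3$ and $\Delta_2\ge2$.
\end{enumerate}
\end{cor}

Part (1) includes the temperature at which the ordered and disordered phases coexist. The fugacity missing from (2) is covered by rapid mixing at the uniqueness threshold \cite{CCYZ25}. The algorithm does not need to know the phases. There are two limitations. The error is $o(1)$, and we do not prove that it can be made smaller than a prescribed inverse polynomial. We also do not treat degenerate matrices.

\subsection{Proof strategy}\label{ss:strategy}

The plan comes from Li's sampler for $\mathbb Z_2$ synchronization \cite{Li26}. There a proposal is built in $n$ steps along a uniformly random order, and each step has relative entropy $O(1/n)$ under the target law. Such errors cannot be summed in total variation. They do give a density ratio that is polynomially bounded off a small set, which is all that an independence Metropolis chain requires. In \cite{Li26} a step reveals one spin. For a general $B$ we have no control over the measures obtained by pinning spins, so our steps reveal the graph instead.

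The \emph{planted law} $\bbP_*(G,\sigma)\propto\wt(G,\sigma)$ is easy to sample, and given $G$ its spins have law $\mu_G$. We start from a planted pair and visit the left half-edges in random order. At each one we switch two edges, so that the half-edge gets the partner it has in the input graph. We then resample the spins in a nearly tree-like block of about $\sqrt m/\log m$ vertices around the switch. The cost of a step is governed by the ratio of the block partition functions after and before the switch.

The first difficulty is to show that this ratio is within $O(m^{-1/2})$ of one in mean square. Its deviation is bilinear in the biases that the block boundary induces at the switched vertices. The squared bias must therefore decay faster than the inverse volume of the block. We show that this follows from dominance of the phase. Global maximality of $\Psi$ is an entropy inequality which rules out reconstruction on the tree. The squared bias at depth $r$ then decays almost like $(b\lambda^2)^r$, and nondegeneracy says precisely that $b\lambda^2<1/b$.

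The second difficulty is that weighted local updates need not keep the intermediate states in equilibrium. We arrange the steps so that, under the target law on paths, every intermediate pair has exactly the law $\bbP_*$. A single estimate about two random edges then controls all the steps. The same estimate transfers the result from the planted law to the uniform law, and it has the following consequence for the full partition function.

\begin{prop}[Stability under switching]\label{prop:switch}
Let $B$ be nondegenerate, let $G$ be planted, and let $G'$ arise by switching two uniformly chosen edges of $G$. Then $\bbE_*(1-Z(G')/Z(G))_+^2\le C/m$. Moreover,
\[
 \lim_{\eta\downarrow0}\limsup_{m\to\infty}\bbP_0\bigl(Z(G)<\eta\,\bbE_0Z\bigr)=0.
\]
\end{prop}

\subsection{Related sampling results}

On random regular bipartite graphs, polymer methods handle the hard-core model at large fugacity or degree, and colorings when $\Delta$ is large compared with $q$ \cite{JKP20,LLLM19}. The ranges $z\gtrsim(\log\Delta)/\Delta$ and $\Delta\gtrsim q\log q$ were reached in \cite{CGSV22}. Combined with the polymer results, \cite{KOT26} covers all fugacities for large $\Delta$. General interaction matrices were treated in \cite{GGS21}, for degrees that are large in terms of $B$. For the Potts ferromagnet, all temperatures are covered when $q$ is large in terms of $\Delta$ \cite{HJP23}. For general $q,\Delta\ge3$, sampling is known in the uniqueness regime \cite{BG21} and up to the order--disorder transition \cite{GGS24}. Further recent work on the uniqueness and low-temperature regimes is surveyed in \cite{GZ26}. Where they apply, most of these algorithms give better accuracy than ours.

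Sampling by inserting edges and repairing locally is due to Efthymiou \cite{Eft16}. The work closest to ours is that of Galanis and Zhang \cite{GZ26}, who sample colorings of $G(n,d/n)$ for large $d$ and $q\ge d/\log d$. They use weighted local repairs, a helper pair of vertices and a final rejection step, and they exploit the fact that the error of a repair is quadratic in the boundary biases. We use that fact too, and the second edge of a switching resembles their helper pair. Their weights form a supermartingale because a coloring never makes much more than a $1-1/q$ fraction of pairs bichromatic. General interactions have no such bound, and our stationary construction replaces it.

The description of dominant phases by matrix norms is from \cite{GSV15,GSVY16}, where lower bounds on $Z(G)$ are obtained by small subgraph conditioning. That hypercontractivity implies a strong data processing inequality goes back to \cite{AG76}, and the use of such inequalities for non-reconstruction is standard \cite{EKPS00,GP23}. The expansion in Lemma~\ref{lem:tree} is of the kind used in \cite{Sly11}.

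\section{Overview of the algorithm}\label{s:algorithm}

From now on $B$ is nondegenerate, $q=\max(|S_1|,|S_2|)$, and $\lambda<1/b$ is the largest value of $\lambda(\pi)$ over the finitely many dominant phases. The constants $C,c>0$ depend only on $\Delta_1,\Delta_2,B$, and $m$ is large. Running time counts arithmetic operations on real numbers and draws from explicitly given finite distributions. We write
\[
 L(G)=Z(G)/\bbE_0Z=m!\,\bbP_*(G).
\]

\subsection{Metropolis correction}

Let $Q$ be a probability distribution on a finite set and let $W\ge0$ be a weight. The independence Metropolis chain at $x$ draws $y\sim Q$ and moves there with probability $\min\{1,W(y)/W(x)\}$, taken to be $1$ if $W(x)=0$. The following bound is standard.

\begin{lem}\label{lem:metro}
Suppose that $W\le M$ and $z=\bbE_QW>0$. From any starting point, the law after $T$ steps is within $e^{-Tz/M}$ of $P=QW/z$ in total variation.
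\end{lem}
\begin{proof}
The chain is reversible for $P$. From any state it moves to $y$ with probability at least $Q(y)W(y)/M=(z/M)P(y)$. Doeblin's coupling gives the claim.
\end{proof}

\subsection{Local switchings}\label{ss:switch}

For distinct left half-edges $i,j$, let $G^{ij}$ be the graph obtained by exchanging $G(i)$ and $G(j)$. The \emph{roots} are the vertices carrying $i,j,G(i),G(j)$, and $G^\circ$ is $G$ without the edges at $i$ and $j$. Let $V_r$ be the set of vertices within distance $r$ of the roots in $G^\circ$, with $V_{-1}=\varnothing$. Let $H_r$ be the graph on $V_r$ formed by the edges of $G^\circ$ that meet $V_{r-1}$. It has at most $Cb^r$ edges. The number of \emph{collisions} is
\[
 c_r=|E(H_r)|-|V_r|+4.
\]
It is nondecreasing in $r$, and it vanishes exactly when $H_r$ consists of four disjoint trees. Put
\[
 R=\bigl\lfloor\log_b(\sqrt m/\log m)\bigr\rfloor.
\]
The \emph{block} $\Lambda$ is $V_{r-1}$ for the largest $r\le R$ with $c_r\le1$, and is empty if there is no such $r$. It is the same for $G$ and for $G^{ij}$.

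For any vertex set $A$, let $Z_A(G,\sigma)$ be the sum of $\wt(G,\sigma')$ over all $\sigma'$ that agree with $\sigma$ outside $A$. For a state $X=(G,\sigma)$ of positive weight, define
\[
 \Theta^A=\frac{Z_A(G^{ij},\sigma)}{Z_A(G,\sigma)},\qquad \Theta=\Theta^\Lambda,\qquad \alpha_{ij}(X)=\min\{1,\Theta\}.
\]
The kernel $M_{ij}$ replaces $G$ by $G^{ij}$ and resamples the spins in $\Lambda$ from $\mu_{G^{ij}}$, given the spins outside $\Lambda$. If $\Theta=0$ it does nothing. We also set $\alpha_{ii}=1$ and let $M_{ii}$ be the identity. If $X'=(G^{ij},\sigma')$ agrees with $X$ outside $\Lambda$, then
\begin{equation}\label{eq:reversible}
 \bbP_*(X)\alpha_{ij}(X)M_{ij}(X,X')\ \propto\ \frac{\wt(X)\wt(X')}{\max\{Z_\Lambda(X),Z_\Lambda(X')\}},
\end{equation}
which is symmetric in $X$ and $X'$.

Adding the two old edges, or the two new edges, to $H_r$ gives a graph with at most two components and with $c_r-2$ more edges than vertices. When $c_r\le1$ this graph has at most one cycle. So dynamic programming computes $\Theta$ and samples $M_{ij}$ in polynomial time.

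A switching that destroys a short cycle changes the partition function by a constant factor. To allow for this, let $\ell$ be the length of the shortest cycle of $G$ through the edge at $i$ or the edge at $j$, counting a double edge as a cycle. Put $\Gamma=q\lambda^\ell$ if $\ell\le R$, and $\Gamma=0$ otherwise. The algorithm does not use $\Gamma$. The following is our main estimate.

\begin{lem}\label{lem:key}
Let $(G,\sigma)\sim\bbP_*$, and let $(i,j)$ be an independent uniform pair of distinct left half-edges. Then
\[
 \bbE_*(1-\Theta)_+^2\le C/m,\qquad \bbE_*(1-e^\Gamma\Theta)_+^2=o(1/m).
\]
\end{lem}

We prove Lemma~\ref{lem:key} in Section~\ref{ss:key}.

\subsection{Sequential construction of the proposal}\label{ss:proposal}

Let $I=(I_1,\dots,I_m)$ be a uniformly random order of the left half-edges, and put $J_t=\{I_t,\dots,I_m\}$. Define
\[
 A_t(X,X')=\frac1{|J_t|}\sum_{j\in J_t}\alpha_{I_tj}(X)M_{I_tj}(X,X'),\qquad
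 a_t(X)=\sum_{X'}A_t(X,X')\in[1/m,1].
\]
By \eqref{eq:reversible}, both $A_t$ and the Markov kernel $K_t=A_t+\operatorname{diag}(1-a_t)$ are reversible for $\bbP_*$. Neither changes the edges at $I_1,\dots,I_{t-1}$. Let $\varepsilon=m^{-3}$, and let $U_t$ be the kernel that runs $K_t$ for a geometric number of steps:
\[
 U_t=\sum_{k\ge0}\frac{\varepsilon}{(1+\varepsilon)^{k+1}}K_t^k=\varepsilon\bigl(\operatorname{diag}(\varepsilon+a_t)-A_t\bigr)^{-1}.
\]
It preserves $\bbP_*$. Multiplying on the right by $\operatorname{diag}(\varepsilon+a_t)-A_t$ gives
\begin{equation}\label{eq:resolvent}
 U_t(X,X')=\frac{\varepsilon\bone_{\{X'=X\}}}{\varepsilon+a_t(X)}+\sum_YU_t(X,Y)\frac{A_t(Y,X')}{\varepsilon+a_t(X')}.
\end{equation}
The second term isolates the last accepted move. The proposal forces this move to agree with the input graph.

\begin{algorithm}[H]
\caption{Sequential proposal: \textsc{SequentialSwitch}$(G,I)$}\label{alg:proposal}
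\begin{algorithmic}[1]
\State Draw $X_0\sim\bbP_*$ and set $W\gets1$.
\For{$t=1,\dots,m$}
 \State Draw $Y_t\sim U_t(X_{t-1},\cdot)$.
 \State Let $j\in J_t$ be the half-edge that is matched to $G(I_t)$ in $Y_t$.
 \State If $\alpha_{I_tj}(Y_t)=0$, return a failure with weight $0$.
 \State Draw $X_t\sim M_{I_tj}(Y_t,\cdot)$ and set $W\gets W\cdot\alpha_{I_tj}(Y_t)/(\varepsilon+a_t(X_t))$.
\EndFor
\State \Return the path $(X_0,Y_1,X_1,\dots,Y_m,X_m)$ and its weight $W$.
\end{algorithmic}
\end{algorithm}

After step $t$, the current graph agrees with $G$ at $I_1,\dots,I_t$. Hence $j$ exists in line~4, and the graph of $X_m$ is $G$. Write $Q_{G,I}$ for the law of the output.

We next define the target law $\bP$ on paths. Draw $I$ uniformly, draw $X_0\sim\bbP_*$, and draw $X_t\sim U_t(X_{t-1},\cdot)$ using the decomposition \eqref{eq:resolvent}. A step that uses the first term is called \emph{idle}. To describe the second term, let $\bQ_t$ be the law, given $I$ and $X_{t-1}$, of a triple $(Y,j,X')$ in which $Y\sim U_t(X_{t-1},\cdot)$, $j$ is uniform in $J_t$, and $X'\sim M_{I_tj}(Y,\cdot)$. The non-idle part of step $t$ has density
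\[
 w_t=\frac{\alpha_{I_tj}(Y)}{\varepsilon+a_t(X')}
\]
with respect to $\bQ_t$. Under $\bP$, given $I$, every $X_t$ has law $\bbP_*$. Let $\cE$ be the event that no step is idle, and put $W=\prod_tw_t$ on $\cE$. Since $\prod_t|J_t|=m!$, every path $\omega$ that ends in the graph $G$ satisfies
\begin{equation}\label{eq:density}
 \bP(\cE,\omega\mid I)=\frac1{m!}\,Q_{G,I}(\omega)W(\omega).
\end{equation}

\begin{lem}\label{lem:warm}
Uniformly in $u\ge1$, we have $\bP(\cE^c\cup\{W>e^u\})\le C/u+o(1)$.
\end{lem}
\begin{proof}
Each step is idle with probability at most $\varepsilon m$, so $\bP(\cE^c)\le1/m$.

Fix $t$. Draw $I$, then $X_{t-1}\sim\bbP_*$, then $(Y,j,X')\sim\bQ_t$, and write $\alpha=\alpha_{I_tj}(Y)$. Given $I$ and $j$, the state $Y$ has law $\bbP_*$. Conditionally on $j\ne I_t$, the pair $(I_t,j)$ is uniform. Since $a_t(Y)=\bbE[\alpha\mid I,Y]$, Lemma~\ref{lem:key} and Jensen's inequality give
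\begin{equation}\label{eq:acc}
 \bbE_*(1-a_t)^2\le\bbE(1-\alpha)^2\le C/m.
\end{equation}
Next, $\Gamma\le q$ implies $\alpha\ge e^{-q}\{1-(1-e^\Gamma\Theta)_+\}$ for $j\ne I_t$. With $a_0=e^{-q}/2$, the second part of Lemma~\ref{lem:key} therefore gives $\bbP_*(a_t<a_0)=o(1/m)$, uniformly in $t$. Thus, with $\bP$-probability $1-o(1)$, every step is \emph{regular}, meaning that it is not idle and $a_t(X_t)\ge a_0$.

Put $\widetilde w_t=w_t\bone_{\{a_t(X')\ge a_0\}}$. Then $|\widetilde w_t-1|\le C\{(1-\alpha)+(1-a_t(X'))+\varepsilon\}$. Reversibility of $A_t$ gives $\bbE[\alpha f(X')]=\bbE_*[a_tf]$ for every $f$. Splitting according to whether $\alpha<1/2$, we obtain
\[
 \bbE(1-a_t(X'))^2\le4\,\bbE(1-\alpha)^2+2\,\bbE_*(1-a_t)^2.
\]
So by \eqref{eq:acc}, the function $\eta_t=\bbE_{\bQ_t}(\widetilde w_t-1)^2$ of $(I,X_{t-1})$ has mean at most $C/m$.

Under $\bP$, let $\xi_t=\log w_t$ if step $t$ is regular, and $\xi_t=0$ otherwise. We have $\bbE_{\bQ_t}\widetilde w_t\le1$, and for $w\ge0$ both $w\log w-(w-1)$ and $w\log^2w$ are at most $(w-1)^2$. Hence, given $I$ and the past,
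\[
 \bbE[\xi_t\mid\text{past}]=\bbE_{\bQ_t}[\widetilde w_t\log\widetilde w_t]\le\eta_t,\qquad
 \bbE[\xi_t^2\mid\text{past}]\le\eta_t.
\]
It follows that $\sum_t\xi_t$ is at most $\sum_t\eta_t$ plus a martingale of variance at most $\bbE\sum_t\eta_t\le C$. The inequalities of Markov and Chebyshev give $\bP(\sum_t\xi_t>u)\le C/u$. When every step is regular, $\sum_t\xi_t=\log W$.
\end{proof}

\section{Analysis of the sequential proposal}\label{s:analysis}

\subsection{Dominant phases and the planted law}\label{ss:phases}

Let $\cD$ be the set of dominant phases and let $\Psi^*=\max\Psi$. For $\pi\in\cD$, put $\psi(x,y)=\pi(x,y)/(\pi_1(x)\pi_2(y))$. The first two parts of the next lemma do not assume nondegeneracy.

\begin{lem}\label{lem:phases}
Let $\pi\in\cD$.
\begin{enumerate}
\item We have $\supp\pi=\supp B$, and for every $\rho$ on $\supp B$,
\begin{gather}
 B(x,y)=e^{\Psi^*}\pi(x,y)\,\pi_1(x)^{-\gamma_1}\pi_2(y)^{-\gamma_2},\label{eq:stationary}\\
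 \Psi^*-\Psi(\rho)=\KL(\rho\|\pi)-\gamma_1\KL(\rho_1\|\pi_1)-\gamma_2\KL(\rho_2\|\pi_2).\label{eq:gap}
\end{gather}
\item We have $b\lambda(\pi)\le1$. The Hessian of $\Psi$ at $\pi$ is negative definite if and only if $b\lambda(\pi)<1$.
\item If $B$ is nondegenerate, then $\cD$ is finite and $\Psi^*-\Psi(\rho)\ge c\operatorname{dist}(\rho,\cD)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\supp\pi\ne\supp B$. By connectivity, some $(x,y)\in\supp B\setminus\supp\pi$ has $\pi_1(x)>0$ or $\pi_2(y)>0$. Moving a small mass $\delta$ to $(x,y)$ increases $\Psi$ by at least $(1-\max_s\gamma_s)\delta\log(1/\delta)-O(\delta)>0$, a contradiction. So $\pi$ is an interior maximum, and $\log B-\log\pi+\gamma_1\log\pi_1+\gamma_2\log\pi_2$ is constant on $\supp B$. Averaging against $\pi$ shows that the constant is $\Psi^*$. This is \eqref{eq:stationary}, and substituting it into \eqref{eq:Psi} gives \eqref{eq:gap}.

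Let $\Pi_1,\Pi_2$ be the conditional expectations on $L^2(\pi)$ given the two coordinates. For $\rho=(1+\delta f)\pi$ with $f$ centered, the right side of \eqref{eq:gap} is
\[
 \tfrac12\delta^2\langle f,(\mathrm{Id}-\gamma_1\Pi_1-\gamma_2\Pi_2)f\rangle+O(\delta^3).
\]
By connectivity, $\lambda(\pi)<1$. The singular value decomposition splits the centered functions into invariant planes, one for each nonzero singular value $s\le\lambda(\pi)$, and a remainder on which the operator has eigenvalues in $\{1,1-\gamma_1,1-\gamma_2\}$. On such a plane the operator has positive trace and determinant
\[
 (1-\gamma_1)(1-\gamma_2)-\gamma_1\gamma_2s^2=(1-\gamma_1)(1-\gamma_2)(1-b^2s^2).
\]
This proves (2), and (3) follows by compactness.
\end{proof}

For a bipartite graph $H$ and spins $\tau$ on its vertices, let
\[
 \omega_\pi(H,\tau)=\prod_{v}\pi_{s(v)}(\tau_v)\prod_{uv\in H}\psi(\tau_u,\tau_v),\qquad
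 \Omega_\pi(H)=\sum_\tau\omega_\pi(H,\tau),
\]
where $s(v)$ is the side of $v$. By \eqref{eq:stationary}, $\wt(G,\sigma)=e^{m\Psi^*}\omega_\pi(G,\sigma)$. We may therefore compute every ratio $\Theta^A$ with $\omega_\pi$, for any $\pi\in\cD$.

On a tree, $\omega_\pi$ is the \emph{broadcast law}: the root has its marginal law under $\pi$, and each child is drawn from the conditional law given its parent. Thus $\Omega_\pi(H)=1$ for a forest. If $H$ has exactly one cycle, of length $\ell$, then $\ell$ is even and $\Omega_\pi(H)$ is the sum of the $\ell$th powers of the singular values of the conditional kernel. In that case
\begin{equation}\label{eq:cycle}
 1\le\Omega_\pi(H)\le1+q\lambda^\ell.
\end{equation}

The \emph{type} of $(G,\sigma)$ is the empirical distribution $\rho$ of the spin pairs on its edges. Write $N_{xy}=m\rho(x,y)$, with row sums $N_x$ and column sums $N_y$. If $\Delta_1$ divides every $N_x$ and $\Delta_2$ divides every $N_y$, the number of pairs $(G,\sigma)$ of type $\rho$ is
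\begin{equation}\label{eq:count}
 \frac{(m/\Delta_1)!}{\prod_x(N_x/\Delta_1)!}\cdot\frac{(m/\Delta_2)!}{\prod_y(N_y/\Delta_2)!}\cdot
 \frac{\prod_xN_x!\prod_yN_y!}{\prod_{x,y}N_{xy}!}.
\end{equation}
Otherwise there are none. Let $\cT_\pi$ be the event that the type is within $C_1\sqrt{(\log m)/m}$ of $\pi$.

\begin{lem}\label{lem:compare}
If $C_1$ is a large enough constant, then $\bbP_*(\bigcup_{\pi\in\cD}\cT_\pi)=1-O(m^{-2})$. Moreover, let $H$ be a set of $O(\sqrt m/\log m)$ edges, specified as pairs of half-edges, and let $\tau$ assign spins to their end vertices. Then
\[
 \bbP_*(H\subset G,\ \sigma\text{ extends }\tau,\ \cT_\pi)\le2\,\bbP_0(H\subset G)\,\omega_\pi(H,\tau).
\]
\end{lem}
\begin{proof}
By \eqref{eq:count} and Stirling's formula, a feasible type $\rho$ contributes $\exp(m\Psi(\rho)+O(\log m))$ to $\bbE_0Z$. There is a feasible type within $O(1/m)$ of $\pi$: take every $N_{xy}$ to be a multiple of $\operatorname{lcm}(\Delta_1,\Delta_2)$. There are polynomially many types, so the first claim follows from Lemma~\ref{lem:phases}(3).

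Now condition on a type that is allowed by $\cT_\pi$. The spins on the two sides are independent uniform arrangements with the prescribed counts. Given $\sigma$, let $e_{xy}$ count the edges of $H$ with spin pair $(x,y)$, with row and column sums $e_x,e_y$. Then $H\subset G$ has probability
\[
 \frac{\prod_{x,y}(N_{xy})_{e_{xy}}}{\prod_x(N_x)_{e_x}\prod_y(N_y)_{e_y}},
\]
where $(N)_e$ is a falling factorial. So each vertex contributes a factor $\pi_{s(v)}(\tau_v)$ and each edge a factor $\psi(\tau_u,\tau_v)/m$, each up to a relative error $O(\sqrt{(\log m)/m})$. There are $O(\sqrt m/\log m)$ factors, so the total relative error is $o(1)$. Finally, $m^{-|H|}\le1/(m)_{|H|}=\bbP_0(H\subset G)$ whenever $H$ is a partial matching.
\end{proof}

\subsection{Decay of the boundary bias on the tree}\label{ss:tree}

Fix $\pi\in\cD$ and a constant $\kappa$ with $b\lambda<\kappa<1$. Consider the broadcast law on the tree of depth $r$, rooted on side $s$, in which each non-leaf vertex on side $s'$ has $\Delta_{s'}-1$ children. Let $f$ be the density, with respect to $\pi_s$, of the law of the root spin given the spins at depth $r$. Put $x_r^s=\bbE\|f-1\|^2$, with the norm of $L^2(\pi_s)$.

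\begin{lem}\label{lem:tree}
For $s=1,2$ and all $r\ge0$, we have $x_r^s\le C\kappa^{2r}b^{-r}$.
\end{lem}
\begin{proof}
We first show that $x_r^s\to0$. For a law $\nu$ on $S_2$, let $\rho^\nu(x,y)=\nu(y)\pi(x\mid y)$. If $\rho^\nu$ is a dominant phase, then \eqref{eq:stationary}, applied to $\pi$ and to $\rho^\nu$, gives
\[
 \bigl(\rho_1^\nu(x)/\pi_1(x)\bigr)^{\gamma_1}=\bigl(\nu(y)/\pi_2(y)\bigr)^{1-\gamma_2}\qquad\text{on }\supp B.
\]
By connectivity both sides are constant, so $\nu=\pi_2$. Thus $\pi$ is the only dominant phase in the compact family $\{\rho^\nu\}$. By Lemma~\ref{lem:phases}(3),
\[
 \Psi^*-\Psi(\rho^\nu)\ge c\|\nu-\pi_2\|^2\ge c'\,\KL(\nu\|\pi_2).
\]
Since $\KL(\rho^\nu\|\pi)=\KL(\nu\|\pi_2)$, identity \eqref{eq:gap} turns this into
\begin{equation}\label{eq:sdpi}
 \frac{\Delta_1-1}{\Delta_1}\,\KL(\rho_1^\nu\|\pi_1)\le\Bigl(\frac1{\Delta_2}-c'\Bigr)\KL(\nu\|\pi_2).
\end{equation}

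Let $\mathcal I_r^s$ be the mutual information between the root and the spins at depth $r$. The subtrees of the children are independent given the root spin, so the informations they carry about it are subadditive. If one subtree gives the child the posterior $\nu$, then it gives the root the posterior $\rho_1^\nu$. Hence \eqref{eq:sdpi} yields $\mathcal I_{r+1}^1/\Delta_1\le(1-c)\,\mathcal I_r^2/\Delta_2$. The same argument applies with the sides exchanged. So $\mathcal I_r^s\to0$, and $x_r^s\to0$ by Pinsker's inequality.

We now find the rate. Let $s'$ be the side opposite to $s$, and consider the tree of depth $r+1$. For each child $k$, let $f_k$ be its posterior density given its own subtree, and put $u_k(x)=\sum_y\pi(y\mid x)f_k(y)-1$. The function $u_k$ is bounded, has $\pi_s$-mean zero, and satisfies $\|u_k\|\le\lambda\|f_k-1\|$. Let $\bbE'$ denote expectation when the observations in the different subtrees are drawn independently from their marginal laws. Under $\bbE'$ the $u_k$ are independent and centered.

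Put $F=\prod_k(1+u_k)$ and $D=\sum_x\pi_s(x)F(x)$. By Bayes' rule, the true law of the observations has density $D$, and $f=F/D$. Therefore $x_{r+1}^s=\bbE'[\|F-D\|^2/D]$. With $P=\sum_{k\ne k'}\|u_k\|\|u_{k'}\|$ and $N=\sum_k\|u_k\|$, we have $D=1+O(P)$ and $F-D=\sum_ku_k+O(P)$. It follows that
\[
 \frac{\|F-D\|^2}{D}\le\Bigl\|\sum_ku_k\Bigr\|^2+CPN.
\]
Indeed, for $D\ge1/2$ this is a direct expansion. For $D<1/2$, the left side equals $D\|f-1\|^2\le C$, while $P$ and $N$ are bounded below. Every term of $PN$ involves at least two different children, so
\[
 x_{r+1}^s\le(\Delta_s-1)\lambda^2x_r^{s'}+C(x_r^{s'})^{3/2}.
\]
Applying this twice gives $x_{r+2}^s\le(b^2\lambda^4+o(1))x_r^s$ as $r\to\infty$. Since $b\lambda^2<\kappa^2/b$, the lemma follows.
\end{proof}

By Jensen's inequality, the same bound holds if the root has fewer children.

\subsection{The switching estimate}\label{ss:key}

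Let $A'\subset A$ be vertex sets that depend only on $(G,i,j)$. Summing over the spins in $A\setminus A'$ shows that $\bbE_*[\Theta^{A'}\mid G,i,j,\sigma_{A^c}]\le\Theta^A$. The function $y\mapsto(1-hy)_+^2$ is convex and nonincreasing for $h\ge0$. Hence, for every $h=h(G,i,j)\ge0$,
\begin{equation}\label{eq:jensen}
 \bbE_*\bigl[(1-h\Theta^{A})_+^2\mid G,i,j\bigr]\le\bbE_*\bigl[(1-h\Theta^{A'})_+^2\mid G,i,j\bigr].
\end{equation}
So we may shrink the block in the analysis.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $H_r^+$ be $H_r$ together with the two old edges, and let $H_r^-$ be $H_r$ together with the two new edges. For fixed $i,j$ and any possible value $H$ of $H_r^+$, the event $\{H_r^+=H\}$ equals $\{H\subset G\}$. Lemma~\ref{lem:compare} therefore applies to $H_r^+$ for all $r\le R$.

Under $\bbP_0$, expose the edges of $H_r^+$ one at a time. For fixed $r$ there are boundedly many exposures, and each causes a collision with conditional probability $O_r(1/m)$. Also, $i$ and $j$ lie at the same vertex with probability $O(1/m)$. Lemma~\ref{lem:compare} carries these bounds over to the planted law. So for fixed $r$, under either law,
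\begin{equation}\label{eq:collisions}
 \bbP(c_r\ge1)=O_r(m^{-1}),\qquad\bbP(c_r\ge2)=O_r(m^{-2}).
\end{equation}
The rest of the proof has three steps.

\textbf{Step 1: Four disjoint trees.} Suppose that $c_r=0$, and use the block $V_{r-1}$. Let $f_1,f_2$ be the posterior densities at the two left roots, each given the depth-$r$ spins of its own tree. Let $f_3,f_4$ be those at their respective partners. Write $[f,f']=\sum_{x,y}\pi(x,y)f(x)f'(y)$. Then
\[
 \Theta^{V_{r-1}}=\frac{Z^-}{Z^+},\qquad Z^+=[f_1,f_3][f_2,f_4],\qquad Z^-=[f_1,f_4][f_2,f_3].
\]
Let $\bbE'$ refer to four independent broadcasts. The marginal of $\omega_\pi(H_r^+,\cdot)$ on the depth-$r$ spins has density $Z^+$ with respect to $\bbE'$. We have $|[f,f']-1|\le\|f-1\|\|f'-1\|$, and all the densities are bounded. Considering $Z^+\ge1/2$ and $Z^+<1/2$ separately, we get from Lemma~\ref{lem:tree} that
\begin{equation}\label{eq:four}
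\begin{split}
 \sum_\tau\omega_\pi(H_r^+,\tau)(1-\Theta^{V_{r-1}})_+^2&=\bbE'\bigl[Z^+(1-Z^-/Z^+)_+^2\bigr]\\
 &\le C\,\bbE'\bigl[(Z^+-1)^2+(Z^--1)^2\bigr]\le C\kappa^{4r}b^{-2r}.
\end{split}
\end{equation}

\textbf{Step 2: No early collision.} On $\{c_0=0\}$, let $r_0$ be the largest $r\le R$ with $c_r=0$. Then $V_{r_0-1}\subset\Lambda$. By \eqref{eq:jensen} we may replace $\Theta$ by $\Theta^{V_{r_0-1}}$. At a cost of $O(m^{-2})$, we may then restrict to $\bigcup_\pi\cT_\pi$.

By Lemma~\ref{lem:compare} and \eqref{eq:four}, the event $\{r_0=R\}$ contributes at most
\[
 C\kappa^{4R}b^{-2R}\le C\kappa^{4R}(\log m)^2/m=o(1/m),
\]
since $\kappa^{4R}$ is at most a negative power of $m$.

If $r_0=r<R$, then $G$ contains a path outside $H_r^+$, with one or two edges, whose ends both lie at depth $r$; the two ends may coincide. Under $\bbP_0$, given $H_r^+$, the expected number of such paths is at most $Cb^{2r}/m$. Adding the path to $H_r^+$, and summing over the spin of its middle vertex if it has one, multiplies $\omega_\pi$ by at most $C$. We apply Lemma~\ref{lem:compare} to the enlarged graph and take a union bound over the paths. By \eqref{eq:four}, the event $\{r_0=r\}$ contributes at most $C\kappa^{4r}/m$. Summing over $r\ge k$ gives, for every fixed $k\ge0$,
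\begin{equation}\label{eq:long}
 \bbE_*\bigl[(1-\Theta)_+^2;\,c_k=0\bigr]\le C\kappa^{4k}/m+o(1/m),
\end{equation}
with $C$ independent of $k$. The case $k=0$ and \eqref{eq:collisions} prove the first claim of the lemma.

\textbf{Step 3: An early collision.} Fix $l>k\ge1$. By \eqref{eq:collisions}, the event $\{c_l\ge2\}$ contributes $o(1/m)$. It remains to consider $\{c_k=c_l=1\}$. Here $V_{l-1}\subset\Lambda$, so we may replace $\Theta$ by $\Theta^{V_{l-1}}$, and then work on $\cT_\pi$.

Put $\Omega^\pm=\Omega_\pi(H_k^\pm)$. Each of $H_k^+$ and $H_k^-$ has at most one cycle, so $\Omega^\pm\ge1$. We claim that
\begin{equation}\label{eq:allowance}
 \Omega^+/\Omega^-\le e^\Gamma.
\end{equation}
If $H_k^+$ has no cycle, then $\Omega^+=1$. If its cycle avoids the two old edges, then $H_k^-$ has the same cycle and $\Omega^+=\Omega^-$. Otherwise the cycle passes through the edge at $i$ or at $j$ and has bounded length, and \eqref{eq:cycle} gives $\Omega^+\le e^\Gamma$. This proves the claim.

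The graph $H_l$ is obtained from $H_k$ by attaching disjoint trees of depth $l-k$ to the vertices $v$ at depth $k$. Let $f_v$ be the posterior density at $v$ given the leaves of its tree. Then $\Theta^{V_{l-1}}=Z^-/Z^+$, where now
\[
 Z^\pm=\sum_\tau\omega_\pi(H_k^\pm,\tau)\prod_vf_v(\tau_v).
\]
As in Step~1, the marginal of $\omega_\pi(H_l^+,\cdot)$ on the leaves has density $Z^+$ with respect to independent broadcasts on the attached trees. Under these broadcasts, $Z^\pm$ is bounded in terms of $k$, and Lemma~\ref{lem:tree} gives $Z^\pm\to\Omega^\pm$ in probability as $l\to\infty$. There are finitely many phases and finitely many shapes of $H_k^\pm$. So by bounded convergence,
\[
 \delta_{k,l}:=\max\ \bbE'\Bigl[Z^+\Bigl(1-\frac{\Omega^+Z^-}{\Omega^-Z^+}\Bigr)_+^2\Bigr]\longrightarrow0\qquad(l\to\infty),
\]
where the maximum is over these phases and shapes. By \eqref{eq:allowance}, Lemma~\ref{lem:compare} and \eqref{eq:collisions},
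\[
 \bbE_*\bigl[(1-e^\Gamma\Theta)_+^2;\,c_k=c_l=1\bigr]\le C_k\delta_{k,l}/m+o(1/m).
\]
Since $\Gamma\ge0$, we may combine this with \eqref{eq:long} to obtain
\[
 \limsup_{m\to\infty}\ m\,\bbE_*(1-e^\Gamma\Theta)_+^2\le C\kappa^{4k}+C_k\delta_{k,l}.
\]
Let $l\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{From the planted law to the uniform law}\label{ss:transfer}

We use the Poincar\'e inequality for random transpositions. The walk has spectral gap $2/(m-1)$ \cite{DS81}. Hence, for every function $\varphi$ on graphs and a uniform pair $i\ne j$,
\begin{equation}\label{eq:poincare}
 \operatorname{Var}_0\varphi\le m\,\bbE_0\bigl(\varphi(G)-\varphi(G^{ij})\bigr)^2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:switch}]
Write $L=L(G)$ and $L'=L(G^{ij})$. Both are positive. Apply \eqref{eq:jensen} with $A'=\Lambda$ and with $A$ the set of all vertices, so that $\Theta^A=L'/L$. Lemma~\ref{lem:key} then gives the first assertion, and also
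\begin{equation}\label{eq:global}
 \bbE_0\bigl[L\,(1-e^\Gamma L'/L)_+^2\bigr]=o(1/m).
\end{equation}

By \eqref{eq:density} and Lemma~\ref{lem:warm}, every set $\mathcal A$ of graphs satisfies
\[
 \bbP_*(G\in\mathcal A)\le C/u+o(1)+e^u\,\bbP_0(\mathcal A).
\]
The set $\{L\ge1/2\}$ has planted probability at least $1/2$. Taking $u$ to be a large constant, we conclude that $\bbP_0(L\ge1/2)\ge c$.

Fix $a\ge1$ and let $\varphi(G)=\min\{1,(1+a^{-1}\log(2L))_+\}$. This function equals $1$ on $\{L\ge1/2\}$ and $0$ on $\{L\le e^{-a}/2\}$. Thus $\operatorname{Var}_0\varphi\ge c\,\bbP_0(L\le e^{-a}/2)$. Suppose that $L>L'$. Since $\min\{1,\log(1/y)\}\le2(1-y)$ for $0<y\le1$,
\[
 0\le\varphi(G)-\varphi(G^{ij})\le\Gamma/a+2(1-e^\Gamma L'/L)_+.
\]
The difference also vanishes unless $2e^aL>1$. The pair $(G,G^{ij})$ is exchangeable, so
\[
 \bbE_0\bigl(\varphi(G)-\varphi(G^{ij})\bigr)^2\le\frac{4\,\bbE_0\Gamma^2}{a^2}+32e^a\,\bbE_0\bigl[L\,(1-e^\Gamma L'/L)_+^2\bigr].
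\]
Under $\bbP_0$, a given edge lies on a cycle of length $\ell\le R$ with probability at most $Cb^\ell/m$. Hence $\bbE_0\Gamma^2\le Cm^{-1}\sum_\ell(b\lambda^2)^\ell\le C/m$. Now \eqref{eq:poincare} and \eqref{eq:global} give
\[
 \limsup_{m\to\infty}\bbP_0(L\le e^{-a}/2)\le C/a^2.\qedhere
\]
\end{proof}

\section{Completion of the proof}\label{s:completion}

\begin{algorithm}[H]
\caption{Sampling by sequential switchings and Metropolis correction}\label{alg:main}
\begin{algorithmic}[1]
\State Compute the total weight of each type from \eqref{eq:count}, and hence $\bbE_0Z$.
\State Draw a uniform order $I$ and keep it fixed. Set $T=m^2$.
\State Call \textsc{SequentialSwitch}$(G,I)$ independently $T+1$ times.
\State Give each output the weight $\overline W=W\bone_{\{W\le m\}}$.
\State Start from the first output, and run the independence Metropolis chain with weight $\overline W$, using the other $T$ outputs as proposals.
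\State \Return the spins of $X_m$ in the final path (arbitrary if it is a failure), and the number $\widehat Z$ equal to $\bbE_0Z$ times the average of $\overline W$ over the $T$ proposals.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\delta(G,I)$ be the conditional $\bP$-probability of $\cE^c\cup\{W>m\}$, given $I$ and given that the final graph is $G$. The final graph is planted, so Lemma~\ref{lem:warm} with $u=\log m$ gives $\bbE_*\delta=o(1)$. For every $\eta>0$,
\[
 \bbE_0\delta\le\bbP_0(L<\eta)+\eta^{-1}\bbE_*\delta.
\]
Proposition~\ref{prop:switch} now shows that $\bbE_0\delta=o(1)$.

Fix $G$ and $I$. Under $\bP$ we have $X_m\sim\bbP_*$, so \eqref{eq:density} gives, for every $\sigma$,
\[
 \bbE_{Q_{G,I}}\overline W=L(G)(1-\delta),\qquad
 \bbE_{Q_{G,I}}\bigl[\overline W;\,X_m=(G,\sigma)\bigr]\le L(G)\mu_G(\sigma).
\]
Under the stationary law of the Metropolis chain, the final spins thus have mass function at most $\mu_G/(1-\delta)$. Their law is therefore within $\delta$ of $\mu_G$. By Lemma~\ref{lem:metro} with $M=m$, the output given $(G,I)$ is within
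\[
 \delta+\exp\{-mL(G)(1-\delta)\}
\]
of $\mu_G$ in total variation. This tends to zero in $\bbP_0$-probability by Proposition~\ref{prop:switch}. Averaging over $I$ proves the first claim. Given $(G,I)$, the ratio $\widehat Z/Z(G)$ has mean $1-\delta$ and variance at most $1/(mL(G))$, which proves the second claim.

For the running time, there are at most $(m+1)^{q^2}$ types. To draw $X_0$, we choose a type with probability proportional to its total weight. We then arrange the spins uniformly and choose a uniform matching with the prescribed edge counts. Each step of $K_t$ and each evaluation of $a_t$ takes polynomial time, by Section~\ref{ss:switch}. We abort the algorithm if any geometric number of steps exceeds $m^4$, which has probability at most $m^4e^{-m/2}$. The worst-case running time is then polynomial.

Finally, a graph drawn from $\bbP_0$ is simple with probability bounded away from zero, and it is then uniform among simple biregular graphs \cite{Wor99}. Given a simple input graph, we label its half-edges uniformly at random. The conclusions survive conditioning on an event of probability bounded below.
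\end{proof}

\appendix
\section{Nondegeneracy of the examples}\label{s:examples}

We prove Corollary~\ref{cor:examples}. The phase diagrams in parts (1)--(3) are known \cite{GSVY16,MWW09,GSV15}. We include short checks for the first two.

\subsection{The Potts ferromagnet}

Subdivide every edge of the $\Delta$-regular graph and take $(\Delta_1,\Delta_2)=(\Delta,2)$. Then $\bbP_0$ is the configuration model for $\Delta$-regular graphs, which is simple with probability bounded away from zero \cite{Wor99}. Put $u=e^\beta-1$, $S_1=[q]$ and $S_2=\{0\}\cup[q]$. Let $B(x,0)=1$, and $B(x,y)=\sqrt u\,\bone_{\{x=y\}}$ for $y\ne0$. Then $BB^\top(x,x')=1+u\bone_{\{x=x'\}}$. So $Z$ is the Potts partition function, and the left spins have the Potts law. It remains to check nondegeneracy.

Write $d=\Delta-1=b^2$. Let $\pi\in\cD$, and let $v\propto\pi_1^{\gamma_1}$ have sum one. By \eqref{eq:stationary}, $\pi(x,y)\propto v_xB(x,y)(B^\top v)_y$, and so $v_x\propto(1+uv_x)^d$. The number $\lambda(\pi)^2$ is the second eigenvalue of the two-step kernel
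\[
 K(x,x')=\frac{v_{x'}(1+u\bone_{\{x=x'\}})}{1+uv_x}.
\]
If two colors have the same value $v_x$, then the difference of their indicators is an eigenfunction, with eigenvalue $k(v_x)=uv_x/(1+uv_x)$.

The function $t\mapsto t/(1+ut)^d$ increases while $dk(t)<1$ and decreases afterwards. So $v$ takes at most two values. If it takes two, the smaller has $dk<1$ and the larger has $dk>1$. By Lemma~\ref{lem:phases}(2), the larger value occurs only once. Thus, after permuting colors, $v\propto(e^{h_*},1,\dots,1)$ with $h_*\ge0$. The only nontrivial eigenvalue left to check is
\[
 K(1,1)-K(2,1)=\phi'(h_*),\qquad \phi(h)=\log\frac{(1+u)e^h+q-1}{e^h+u+q-1}.
\]
When $h_*=0$, all the nontrivial eigenvalues equal this one.

Next, $v$ maximizes $N(v)=\|B^\top v\|_2/\|v\|_{1/\gamma_1}$ over positive vectors. To see this, take a positive $r$ with $\|r\|_{1/\gamma_1}=1$, and put $s=B^\top r/N(r)$ and $\rho(x,y)=r_xB(x,y)s_y/N(r)$. The vectors $r^{1/\gamma_1}$ and $s^2$ are probability vectors, so Gibbs' inequality gives $\log N(r)\le\Psi(\rho)\le\Psi^*$. On the other hand, $\log N(v)=\Psi^*$ by \eqref{eq:stationary}.

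The derivative of $N(e^h,1,\dots,1)$ has the sign of $\chi(h)=d\phi(h)-h$. Suppose that $d\phi'(h_*)=1$. Then $\chi(h_*)=\chi'(h_*)=0$, and maximality forces $\chi''(h_*)=0$. Now $\phi'$ is a difference of two shifted logistic functions. Its only critical point is its strict maximum $h_0$, given by $e^{2h_0}=(q-1)(u+q-1)/(1+u)$. So $h_*=h_0$, and $\chi$ is strictly decreasing with its only zero at $h_0$. But $\chi(0)=0$, while $h_0>0$ for $q\ge3$. This contradiction shows that $d\lambda(\pi)^2<1$.

\subsection{The hard-core model}

Here $\Delta_1=\Delta_2=\Delta$ and $b=\Delta-1$. At fugacity $z>0$, take $B(0,0)=1$, $B(0,1)=B(1,0)=z^{1/\Delta}$ and $B(1,1)=0$. For $\pi\in\cD$, put $x=\pi(1,0)/\pi(0,0)$ and $y=\pi(0,1)/\pi(0,0)$. Then \eqref{eq:stationary} and a direct computation give
\[
 x=\frac z{(1+y)^b},\qquad y=\frac z{(1+x)^b},\qquad\lambda(\pi)^2=\frac{xy}{(1+x)(1+y)}.
\]
If $x=y$, then $b\lambda(\pi)=1$ forces $x=1/(b-1)$, that is, $z=z_c$. Otherwise let $t=(1+x)/(1+y)\ne1$. Then $x=t^by$, and solving for $y$ gives
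\[
 \lambda(\pi)^2=\frac{t^{b-1}}{(1+t+\dots+t^{b-1})^2}.
\]
This is less than $1/b^2$ by the inequality of arithmetic and geometric means.

\subsection{Colorings and generic matrices}

For $B(x,y)=\bone_{\{x\ne y\}}$ and even $q$ with $4\le q<\Delta$, it is proved in \cite{GSV15} that every dominant phase is Hessian dominant. This means that $\Psi$, maximized over $\rho$ with given marginals, has negative definite Hessian as a function of the marginals. For fixed marginals, $\Psi$ is the entropy plus an affine function, so its Hessian in those directions is negative definite too. Hence the full Hessian is negative definite, and Lemma~\ref{lem:phases}(2) gives (3).

For (4), fix the support. The value $\Psi^*$ is a finite convex function of $\log B$, so by Alexandrov's theorem it is twice differentiable almost everywhere. At such a point the dominant phase $\pi$ is unique, since it equals the gradient. For some $C$ and all small perturbations $h$ of $\log B$, we then have
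\[
 \Psi(\rho)+\langle\rho,h\rangle\le\Psi^*+\langle\pi,h\rangle+C\|h\|^2\qquad\text{for all }\rho.
\]
Taking $h=(\rho-\pi)/(2C)$ gives $\Psi(\rho)\le\Psi^*-\|\rho-\pi\|^2/(4C)$ for $\rho$ near $\pi$. So the Hessian at $\pi$ is negative definite. \qed

\end{document}
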